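# On commensurability of right-angled Artin groups: a local-global principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two right-angled Artin groups are commensurable if and only if their profinite completions are commensurable. No condition is imposed on the defining graphs, and commensurability of the pro-$p$ completions for one prime $p$ is already sufficient. These results follow from a rigidity theorem: a fully invariant finite index subgroup of a RAAG is determined, among all finite index subgroups of all RAAGs, by its finite quotients. The proof corrects a given profinite isomorphism by finitely many twists, until it comes from an isomorphism of the discrete groups.

## 1. Introduction

### 1.1. Context of the problem

Two groups are *commensurable* if they have isomorphic subgroups of finite index. The right-angled Artin group, or RAAG, $\mathbb G(\Gamma)$ is generated by the vertices of a finite graph $\Gamma$, with the relations that adjacent vertices commute. The group determines the graph [Dr], but the classification of RAAGs up to commensurability is a basic open problem, see [BGT]. The known results concern special classes of graphs, such as those in [KK, Hu1, Hu2]. Trees already show how delicate the problem is. All trees of diameter at least $3$ define quasi-isometric groups [BN], yet Casals-Ruiz, Kazachkov and Zakharov found infinitely many commensurability classes among them [CKZ1, CKZ2].

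The method of [CKZ1, CKZ2] is to extract finite data from an isomorphism of finite index subgroups: an isomorphism between finite quotients of extension graphs, and from it a system of linear equations. The return from finite data to an isomorphism is made by hand. In [CKZ2, Section 1.3] the authors ask whether their finite conditions are sufficient, for trees and then for all graphs, and propose to glue isomorphisms between centralisers by induction. Two obstacles appear for general graphs. Because of transvections the extension graph is not an invariant, and the splittings over centralisers cross one another.

In this paper we carry out such a gluing for all graphs. The data we start from are the finite quotients of the groups, in place of a linear system. We prove that commensurability of RAAGs has no obstruction other than those visible in finite quotients.

This principle fails for arithmetic groups [Ak]. It holds for closed graph manifold groups [Wi] and for lattices in $\mathrm{PSL}_2(\mathbb C)$ [Xu]. For RAAGs, the closest result is that of Kropholler and Wilkes [KW]: the pro-$p$ completion of $\mathbb G(\Gamma)$ determines $\Gamma$. See [CHMV, Li] for related theorems. The proof in [KW] reads the graph from the cohomology ring, and does not apply to finite index subgroups, which in general are not RAAGs.

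### 1.2. Results and strategy of the proof

**Theorem 1.1.** *Let $\Gamma$ and $\Gamma'$ be finite graphs. Then $\mathbb G(\Gamma)$ and $\mathbb G(\Gamma')$ are commensurable if and only if their profinite completions have isomorphic open subgroups.*

We prove a more precise statement. Fix a non-trivial class $\mathcal C$ of finite groups closed under subgroups, quotients and extensions, for instance all finite groups or all finite $p$-groups. A subgroup of a discrete group is *open* if it contains a normal subgroup with quotient in $\mathcal C$. We write $\widehat H$ for the pro-$\mathcal C$ completion of $H$.

Call a subgroup of a RAAG *split* if it is normal and is mapped into itself by every retraction which kills some vertices and fixes the others. Fully invariant subgroups are split.

**Theorem 1.2.** *Let $H$ be an open subgroup of $\mathbb G(\Gamma)$ and let $H'$ be a split open subgroup of $\mathbb G(\Gamma')$. If $\widehat H\cong\widehat{H'}$, then $H\cong H'$.*

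The case where $H$ and $H'$ are the whole groups is the result of [KW]. The hypothesis on $H'$ cannot be removed, see Example 7.1.

**Corollary 1.3.** *Let $p$ be a prime. The pro-$p$ completions of two RAAGs have isomorphic open subgroups if and only if the RAAGs have isomorphic subnormal subgroups of $p$-power index. In particular, the RAAGs are then commensurable.*

**Corollary 1.4.** *Let $G_1$ and $G_2$ each be commensurable with a RAAG. If $G_1$ and $G_2$ have the same finite quotients, then they are commensurable.*

Thus every commensurability invariant of RAAGs is an invariant of the commensurability class of the profinite, or pro-$p$, completion. For example, by [CKZ2, Theorem 1.1], the completions of the RAAGs defined by paths of different lengths greater than $3$ have no isomorphic open subgroups.

An isomorphism $\Phi:\widehat H\to\widehat{H'}$ is usually far from mapping $H$ to a conjugate of $H'$. We correct it in three steps.

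- In Sections 2 and 3 we define a family of parabolic subgroups, the *factors*, and show that $\Phi$ induces a bijection between factors. We then single out the pairs of factors, called *tied*, whose relative position survives every such isomorphism.
- In Section 4 we attach a splitting to each factor, and show that its branches are controlled by tied pairs.
- In Sections 5 and 6 we twist $\Phi$ along these splittings, starting from the smallest factors. Each twist makes $\Phi$ discrete on one more orbit of factors and preserves what was achieved before. This is how we avoid the problem of crossing splittings. The proof ends in Section 7.

The factors are modelled on the factor systems of [BHS] and the stable subgraphs of [Hu1]. Branches and tied pairs are inspired by [BKS, Hu2]. The twists are profinite versions of the partial conjugations and transvections in Laurence's theorem [La].

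### 1.3. Related problems and further research

Our criterion involves all finite quotients at once. It does not give an algorithm, and we do not address the sufficiency of the linear systems of [CKZ2].

We use the RAAG structure on both sides of $\Phi$, and it is natural to ask whether one side is enough.

**Question 1.5.** Is a virtually compact special group commensurable with a RAAG whenever their profinite completions are commensurable?

## 2. Parabolic subgroups of completed RAAGs

In this section we collect the facts on parabolic subgroups that we need. Lemmas 2.2 and 2.3 are close to results of [CPZ]. We include proofs of the forms used here.

### 2.1. Notation

Let $G=\mathbb G(\Gamma)$ and $V=V(\Gamma)$. Let $\pi$ be the set of primes dividing orders of groups in $\mathcal C$. Subgroups of pro-$\mathcal C$ groups are closed, unless they are given as subgroups of $G$. We write $N(\cdot)$ and $C(\cdot)$ for normalisers and centralisers in $\widehat G$.

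The group $G$ embeds in $\widehat G$, which is torsion-free [CPZ]. The closure of an open subgroup $H\le G$ is $\widehat H$, and every open subgroup of $\widehat G$ arises in this way [RZ].

For $S\subseteq V$, let $S^\perp$ be the set of vertices adjacent to all vertices of $S$, and let $S^+=S\cup S^\perp$. Thus $v^\perp$ is the link and $v^+$ is the star of a vertex $v$. Let $G_S=\langle S\rangle$. Its closure $\widehat G_S$ is its completion, since there is a retraction $\rho_S:\widehat G\to\widehat G_S$ killing $V\smallsetminus S$. From $\rho_S\rho_T=\rho_{S\cap T}$ we get $\widehat G_S\cap\widehat G_T=\widehat G_{S\cap T}$. Also $\widehat G_S\cap G=G_S$. Cosets $g\widehat G_S$ are called *standard cosets*.

A *parabolic subgroup* is a subgroup $P=g\widehat G_Sg^{-1}$. Its *type* $t(P)=S$ can be read in the abelianisation. It is *standard* if one can take $g=1$, and *rational* if one can take $g\in G$. We identify a standard parabolic subgroup with its type. We call $S$, and $P$, *irreducible* if $S$ has at least two vertices and is not a join. Every parabolic subgroup decomposes as $A\times Q_1\times\dots\times Q_k$, with $A$ abelian parabolic and the $Q_i$ irreducible.

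### 2.2. Trees

Suppose that $G$ is the fundamental group of a finite graph of groups whose vertex and edge groups are of the form $G_S$. Then $\widehat G$ acts on a pro-$\mathcal C$ tree with the same quotient, whose stabilisers are the conjugates of the corresponding groups $\widehat G_S$. See [Ri, Chapter 6] and [CPZ]. We use the following facts from [Ri, 2.4.9, 4.1.6, 2.4.12, 4.1.2].

- **(T1)** Connected closed subgraphs, and non-empty intersections of subtrees, are subtrees.
- **(T2)** A group fixing two distinct vertices fixes an edge.
- **(T3)** A group fixing no vertex has a unique minimal invariant subtree.
- **(T4)** A group acting freely is projective, so its Sylow subgroups are free pro-$p$ groups.

In our trees the set of edges is closed. Hence, in a subtree with more than one vertex, every vertex lies on an edge.

For $w\in V$, the group $G$ is an HNN extension of $G_{V\smallsetminus w}$ over $G_{w^\perp}$. Let $\mathcal T_w$ be the corresponding pro-$\mathcal C$ tree, with base vertex $v_w$ and base edge $e_w$. A standard coset $R=g\widehat G_S$ spans a subtree $\Sigma_w(R)$. This is the vertex $gv_w$ if $w\notin S$, and $Rv_w\cup Re_w$ if $w\in S$.

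**Lemma 2.1.**
1. *If finitely many standard cosets meet pairwise, they have a common point. If each of them meets $G$, this point can be chosen in $G$.*
2. *If standard cosets $R_1,R_2$ are disjoint, then $\Sigma_w(R_1)$ and $\Sigma_w(R_2)$ are disjoint for some $w$.*

*Proof.* (1) A non-empty intersection of two standard cosets is a standard coset. So for the first claim it suffices to treat three cosets. After translation they are $\widehat G_S$, $\widehat G_T$ and $R=s\widehat G_U=t\widehat G_U$, with $s\in\widehat G_S$ and $t\in\widehat G_T$. Since $s^{-1}\rho_S(t)=\rho_S(s^{-1}t)\in\widehat G_U$, the point $\rho_S(t)$ lies in all three.

For the second claim it suffices to treat $\widehat G_S$ and $g\widehat G_T$ with $g\in G$. Write $g=st$ with $s\in\widehat G_S$ and $t\in\widehat G_T$. Then $\rho_S(g)=s\rho_S(t)$ lies in $G$ and in both cosets.

(2) Choose a standard coset which meets $R_1$ and $R_2$ and has minimal type $U$. Translate it to $\widehat G_U$. Then $U\ne\emptyset$ and $\rho_U(R_i)\subseteq R_i$. Let $w\in U$. If the subtrees met, some coset $h\widehat G_{V\smallsetminus w}$ would meet $R_1$ and $R_2$. So would $\rho_U(h)\widehat G_{U\smallsetminus w}$, contrary to minimality. ∎

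### 2.3. Normalisers and centralisers

**Lemma 2.2.**
1. *If $P=g\widehat G_Tg^{-1}\le\widehat G_S$, then $T\subseteq S$ and $P=\rho_S(g)\widehat G_T\rho_S(g)^{-1}$.*
2. *Every subgroup $E$ lies in a smallest parabolic subgroup $\operatorname{pc}(E)$. Moreover $N(\widehat G_S)=\widehat G_{S^+}$.*
3. *If $M$ is open in a parabolic subgroup $P$, then $\operatorname{pc}(M)=P$. If $M$ normalises $E$, then $P$ normalises $\operatorname{pc}(E)$.*

*Proof.* For (1), apply $\rho_S$.

For (2), take a parabolic subgroup containing $E$ whose type $S$ is as small as possible. We may assume that it is $\widehat G_S$. If $E\le P=g\widehat G_Tg^{-1}$, then applying $\rho_S$ gives $S\subseteq T$. Applying the retraction onto $P$ then gives $E\le h\widehat G_Sh^{-1}\le P$ for some $h$. Both claims follow if we show that $E\le h\widehat G_Sh^{-1}$ forces $h\in\widehat G_{S^+}$.

Let $w\notin S^+$. Then $E$ fixes $v_w$ and $hv_w$. If these were distinct, $E$ would be conjugate into $\widehat G_{w^\perp}$ by (T2), and $S\subseteq w^\perp$, which is false. So $h\in\widehat G_{V\smallsetminus w}$ for all $w\notin S^+$, as required.

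The first claim of (3) follows from (1) and abelianisation. The second follows because $N(\operatorname{pc}(E))$ is parabolic and contains $M$. ∎

Call a pro-$\mathcal C$ group *small* if its Sylow $p$-subgroups are procyclic, possibly trivial, for some $p\in\pi$. Subgroups and quotients of small groups are small.

**Lemma 2.3.** *Let $Q$ be an irreducible parabolic subgroup.*
1. *If $\operatorname{pc}(E)=Q$ and $C_Q(E)\neq1$, then $E$ and $C_Q(E)$ are small, and each of their non-trivial elements $y$ has $\operatorname{pc}(y)=Q$.*
2. *If $M$ is open in $Q$, then $M$ and $[M,M]$ are not small and have trivial centraliser in $Q$.*
3. *Two non-trivial commuting subgroups of $Q$ do not generate an open subgroup.*
4. *If an open subgroup of $A\times Q_1\times\dots\times Q_k$ is a direct product $E\times M_0$ with $E$ small, then $E\le A$.*

*Proof.* We may assume that $Q$ is standard. By irreducibility, $Q$ normalises no proper non-trivial parabolic subgroup of $Q$.

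(1) Let $1\ne y\in C_Q(E)$. Then $E$, and hence $Q$, normalises $\operatorname{pc}(y)$, so $\operatorname{pc}(y)=Q$. For the same reason all non-trivial elements of $C_Q(y)$ have parabolic closure $Q$. So $C_Q(y)$ acts freely on $\mathcal T_w$ for $w\in t(Q)$. Choose $y$ generating a pro-$p$ group. A Sylow $p$-subgroup of $C_Q(y)$ is free with non-trivial centre, hence procyclic. Thus $E\le C_Q(y)$ is small. Now exchange the roles of $E$ and $C_Q(E)$.

(2) Retracting onto two non-adjacent vertices, we see that $M$ maps onto a non-abelian free pro-$p$ group for each $p\in\pi$. So $M$ and $[M,M]$ are not small. Both have parabolic closure $Q$ by Lemma 2.2(3), and (1) applies.

(3) Otherwise both subgroups have parabolic closure $Q$. Write a non-trivial power of a vertex $u$ as $yz$, with $y$ in the first subgroup and $z$ in the second. Then $y$ and $z$ commute with this power, so they lie in the proper parabolic subgroup $Q\cap\widehat G_{u^+}$. By (1), $y=z=1$, which is absurd.

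(4) By (3), one of the projections of $E$ and $M_0$ to $Q_i$ is trivial and the other is open. By (2), the projection of $E$ is not open. ∎

Since $C(E)\le N(\operatorname{pc}(E))$, we obtain a description of centralisers. If $\operatorname{pc}(E)=A\times Q_1\times\dots\times Q_k$, then
$$C(E)=C(\operatorname{pc}(E))\times E_1\times\dots\times E_k, \tag{2.1}$$
where the small group $E_i$ is the centraliser in $Q_i$ of the projection of $E$. The group $C(\widehat G_S)$ is generated by $S^\perp$ and the central vertices of $S$. It is also the centraliser of every open subgroup of $\widehat G_S$.

## 3. The factor graph

The goal of this section is to construct a replacement for the extension graph that is invariant under isomorphisms of open subgroups.

### 3.1. Factors

Two vertices are *twins* if they have the same star.

**Definition 3.1** (Factor). A *factor type* is either an irreducible set $S$ with $S^{\perp\perp}=S$, or the set of twins of a vertex $v$ with $v^{\perp\perp}=\{v\}$. A *factor* is a parabolic subgroup $X$ whose type is a factor type. Factors of the second kind are the abelian ones. The *region* of $X$ is
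$$R(X)=\{g\in\widehat G: X=g\widehat G_{t(X)}g^{-1}\},$$
a coset of $\widehat G_{t(X)^+}$. The *hull* of $X$ is $\widetilde X=C(C(X))$.

For a vertex $u$, let $S_u=u^{\perp\perp}$ if this set has more than one element, and let $S_u$ be the set of twins of $u$ otherwise. Since $u$ is isolated in $u^{\perp\perp}$, the set $S_u$ is a factor type. It contains $u$, and $u^\perp\subseteq S_u^+$.

**Lemma 3.2.** *Let $S,S_1,\dots,S_k$ be factor types.*
1. *If $u\in S$, then $S_u\subseteq S$. If $u\in S^\perp$, then $S_u\subseteq S^\perp$.*
2. *An irreducible join factor of the link of any set is a factor type.*
3. *The sets $V$ and $S\cap S_1^+\cap\dots\cap S_k^+$ are joins of factor types. The type of the hull of $S$ is the join of $S$ and some abelian factor types.*

*Proof.* (1) The operation $\perp\perp$ is monotone and fixes links, among which are the irreducible factor types. If $S$ is abelian, then $S_u=S$ for $u\in S$. It remains to check that $S$, and hence $S^\perp$, is a union of twin classes when $S$ is irreducible. A twin $u'$ of $u\in S$ is not in $S^\perp$, because $u$ has a non-neighbour in $S$. So $S^\perp\subseteq u'^\perp$ and $u'\in S$.

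(2) Let $Q$ be an irreducible join factor of a set $I$ with $Q^{\perp\perp}\subseteq I$. As $Q^{\perp\perp}$ is disjoint from $Q^\perp\supseteq I\smallsetminus Q$, we have $Q^{\perp\perp}=Q$. This applies when $I$ is a link.

(3) Let $I$ be $V$, the given intersection, or $S^\perp$. By (1), $I$ is a union of sets $S_u$. If $u$ is central in $I$, then $S_u$ is abelian and consists of central vertices. An irreducible join factor $Q$ of the intersection lies in $S$, and in $S_i$ or $S_i^\perp$ for each $i$. So $Q^{\perp\perp}\subseteq I$, and the argument for (2) applies. Finally, the type of the hull consists of $S$ and the central vertices of $S^\perp$. ∎

A parabolic subgroup whose type is a join of factor types is a direct product of factors, which we call its *constituents*. By Lemmas 2.2(1) and 3.2(1), they are the maximal factors contained in it.

A factor $X$ is determined by $C(X)$, or equally by $\widetilde X$. Indeed, if $\widetilde X$ is non-abelian, then $X$ is its only non-abelian constituent. Otherwise $X$ is the only constituent with centraliser $C(X)$. In particular $N(X)=N(C(X))$.

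For factors $Z$ and $X$, write $Z\preceq X$ if $Z\le N(X)$. Equivalently, $Z\le X$ or $Z$ commutes with $X$.

### 3.2. Invariance of factors

Let $\Phi:\widehat H\to\widehat{H'}$ be an isomorphism between open subgroups of $\widehat G$ and $\widehat{G'}$, where $G'=\mathbb G(\Gamma')$. Parabolic subgroups $P$ and $P'$ *correspond* if $\Phi(P\cap\widehat H)=P'\cap\widehat{H'}$. Correspondence respects inclusions, centralisers and normalisers.

**Proposition 3.3.** *There is a $\Phi$-equivariant bijection $X\mapsto X'$ between the factors of $\widehat G$ and those of $\widehat{G'}$ such that $C(X)$ corresponds to $C(X')$. It preserves inclusion and commutation. Moreover, $N(X)$ and $\widetilde X$ correspond to $N(X')$ and $\widetilde{X'}$.*

*Proof.* Let $P$ be the centraliser of a parabolic subgroup. By (2.1),
$$\Phi(P\cap\widehat H)=(P'\times E_1\times\dots\times E_k)\cap\widehat{H'},$$
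where $P'$ is the centraliser of a parabolic subgroup, each $E_i$ is a small subgroup of an irreducible parabolic subgroup $Q_i$, and $P',Q_1,\dots,Q_k$ commute. Put $M'=P'\cap\widehat{H'}$ and $E_i'=E_i\cap\widehat{H'}$. The group $M=\Phi^{-1}(M'\times E_1'\times\dots\times E_k')$ is open in $P$. By Lemma 2.3(4), each $\Phi^{-1}(E_i')$ is central in $P$.

Suppose that $X$ is non-abelian, and take $P=\widetilde X$. Let $Q'$ be the product of the irreducible direct factors of $P'$. Since $\Phi([M,M])=[M',M']$, taking centralisers shows that $C(X)$ corresponds to $C(Q')$. The quotient of $M$ by its centre is isomorphic to an open subgroup of $X$, and to an open subgroup of $Q'$. By Lemma 2.3(3), $Q'$ is irreducible. By Lemma 3.2(2) it is a factor.

Suppose that $X$ is abelian. We may assume that it is standard and contains the vertex $v$. Take $P=C(X)=\widehat G_{v^+}=A\times Q$, where $A$ is the centre. We first prove:

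$(*)$ *If $E\times M_0$ is open in $P$ and $E$ is small, then $C(M_0)\le C(E)$.*

We have $E\le A$. So $\operatorname{pc}(M_0)=A_0\times Q$ for a standard $A_0\le A$, and $C(M_0)=C(A_0\times Q)$ by (2.1). The small group $E$ maps onto an open subgroup of $A/A_0$, which therefore has rank at most one. If $(*)$ fails, some vertex $u$ commutes with all vertices of $v^+$ except one vertex $a\in A$. As $a$ is central in $v^+$, we have $u\notin v^+$. Hence $a=v$ and $u\in v^{\perp\perp}\smallsetminus\{v\}$, a contradiction.

By $(*)$, the group $Q_i\cap\widehat{H'}$ commutes with $E_i'$. So $E_i'=1$ by Lemma 2.3(2), and $E_i=1$ by torsion-freeness. Thus $P$ corresponds to $P'$, which we may assume to be standard.

Let $u$ be a central vertex of $P'$. Another vertex of $u^{\perp\perp}$ would commute with $t(P')\smallsetminus\{u\}$ and not with $u$. Passing to powers, this contradicts $(*)$. So $S_u$ is abelian. Applying the above to $\Phi^{-1}$, we find a parabolic subgroup $P_u\ge P$ which corresponds to $C(S_u)$.

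Choose $n\ge1$ with $u^n\in H'$ for all these $u$. The elements $y_u=\Phi^{-1}(u^n)$ generate an open subgroup of $A$, so one of them has non-zero $v$-coordinate. For this $u$ we get $P_u\le C(y_u)\le C(v)=P$. Hence $C(X)$ corresponds to $C(S_u)$.

Since factors are determined by their centralisers, we obtain an equivariant bijection, and normalisers and hulls correspond. Finally, $Z$ commutes with $X$ if and only if $\widetilde Z\le C(X)$. Also $Z\le X$ if and only if either $Z=X$, or $\widetilde Z\le\widetilde X$ and $Z$ does not commute with $X$. ∎

### 3.3. Tied factors

**Definition 3.4** (Factor graph, tied factors). The *factor graph* $\mathfrak F$ has the factors of $\widehat G$ as vertices. Two distinct factors are adjacent if one is $\preceq$ the other. For a factor $Z$, let $\mathfrak F_Z$ be the full subgraph on the factors $X$ with $Z\not\preceq X$. Factors $X_1$ and $X_2$ are *tied* if they are joined by a finite path in every $\mathfrak F_Z$ which contains both of them.

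Equal or adjacent factors are tied, and their regions meet by Lemma 2.2(1). Being tied is invariant under conjugation and under the bijection of Proposition 3.3.

Write $\Sigma_w(X)=\Sigma_w(R(X))$. To an edge $f=ge_w$ of $\mathcal T_w$ we assign the factor $Z_f=g\widehat G_{S_w}g^{-1}$. Then
$$f\in\Sigma_w(X)\iff Z_f\preceq X. \tag{3.1}$$
The forward implication is Lemma 3.2(1). Conversely, let $Z_f\preceq X$. Then $S_w\subseteq t(X)^+$, and $g=g_0ab$ with $g_0\in R(X)$, $a\in\widehat G_{S_w}$ and $b\in\widehat G_{S_w^\perp}$. Here $g_0a\in R(X)$, and $b$ fixes $e_w$.

**Lemma 3.5.**
1. *The regions of tied factors meet.*
2. *If $Y,X_1,X_2$ are pairwise tied, then every constituent $W$ of $Y\cap N(X_1)$ is tied to $X_2$.*
3. *Let $X_0,\dots,X_n$ be a path such that no factor $Z\le Y$ satisfies $Z\preceq X_j$ for any $j$. If $g\in R(Y)\cap R(X_0)$ and $\bar g\in R(Y)\cap R(X_n)$, then $\rho_{t(Y)}(g)=\rho_{t(Y)}(\bar g)$.*

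*Proof.* (1) Suppose that $R(X_1)$ and $R(X_2)$ are disjoint. By Lemma 2.1(2), so are $\Sigma_w(X_1)$ and $\Sigma_w(X_2)$ for some $w$. The smallest subtree containing both has an edge $f$ which lies in neither. By (3.1), $X_1,X_2\in\mathfrak F_{Z_f}$. If $X_1$ and $X_2$ were tied, a path joining them in $\mathfrak F_{Z_f}$ would give a connected union of subtrees which contains both and misses $f$. This is impossible.

(2) The constituents exist by (1) and Lemma 3.2(3). Let $W,X_2\in\mathfrak F_Z$. If $Y\in\mathfrak F_Z$, join $W$ to $X_2$ through $Y$. Otherwise $Z\le Y$, since $Z$ does not commute with $W$. As $Y\cap N(X_1)\le N(W)$, we get $X_1\in\mathfrak F_Z$, and we join $W$ to $X_2$ through $X_1$.

(3) We may assume that $Y$ is standard. Put $p=\rho_Y(g)$ and $\bar p=\rho_Y(\bar g)$. If $p\ne\bar p$, there is a vertex $w$ of $Y$ with $p^{-1}\bar p\notin\widehat G_{Y\smallsetminus w}$. Then $gv_w=pv_w$ and $\bar gv_w=\bar pv_w$ are distinct. They lie in both of the subtrees $\Sigma_w(\widehat G_Y)$ and $\bigcup_j\Sigma_w(X_j)$. By (T1), these subtrees share an edge $f$. Then $Z_f\le Y$ and $Z_f\preceq X_j$ for some $j$, a contradiction. ∎

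## 4. The splitting along a factor

In this section $Y$ is a standard factor and $L=Y^\perp$. We describe a splitting of $G$ with vertex group $G_{Y^+}$, and express its branches in terms of the factor graph.

### 4.1. Branches

Let $Y_0=\{u\in Y:S_u=Y\}$. If $Y$ is abelian, then $Y_0=Y$. Otherwise $Y_0$ consists of the vertices with link $L$.

Let $\Delta$ run through the components of $\Gamma\smallsetminus(L\cup Y_0)$, together with the empty set. Let $\partial\Delta$ be the set of vertices outside $\Delta$ with a neighbour in $\Delta$. Then $\partial\Delta\subseteq L$. So $G$ is the fundamental group of a graph of groups on a star $\Theta$, with

- the group $G_{Y^+}$ at the centre $o$;
- the group $G_{\Delta\cup\partial\Delta}$ at the leaf $x_\Delta$;
- the group $G_{(\Delta\cap Y)\cup\partial\Delta}$ on the edge $e_\Delta$.

The empty set is included only to ensure that $\Theta$ has a leaf. Let $\mathcal T$ be the Bass–Serre tree and $\widehat{\mathcal T}$ the pro-$\mathcal C$ tree. We call the translates of $o$ *centres*, and the other vertices *outer*.

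**Lemma 4.1.**
1. *If $S$ is a factor type with $Y\not\subseteq S^+$, then $S$ meets exactly one component $\Delta=\Delta(S)$, and $S^+\subseteq\Delta\cup\partial\Delta$. Adjacent standard factors in $\mathfrak F_Y$ have the same component.*
2. *If $|\Delta|\ge2$, the standard factors with component $\Delta$ span a connected subgraph of $\mathfrak F_Y$ containing $S_u$ for all $u\in\Delta$. Each generator of the edge group of $e_\Delta$ normalises one of them.*
3. *If $\Delta=\{u\}$, then $u\notin Y$, and $S_u$ is non-abelian, contains $Y$, and has link $\partial\Delta$.*

*Proof.* (1) The set $S$ is not contained in $L$, and it misses $Y_0$ by Lemma 3.2(1). So it contains a vertex $u$ of some $\Delta$, and $S^\perp\subseteq u^+\subseteq\Delta\cup\partial\Delta$. If $S$ is abelian, then $S^+=u^+$. Otherwise $S^\perp\not\subseteq L$, for else $Y\subseteq S^{\perp\perp}=S$. So $S$ lies in the link of a vertex of $\Delta$. The other claims follow, since $\Delta\cup\partial\Delta$ meets no other component.

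(2) Let $u\in\Delta$. Since $u\notin L$, we have $Y\not\subseteq S_u^\perp$. If $Y\subseteq S_u$, then either $S_u$ is abelian and $u\in Y_0$, or $u^\perp\subseteq L$. Both are false, so $S_u\in\mathfrak F_Y$. If $u,y\in\Delta$ are adjacent, then $S_y\preceq S_u$. If $u\in S$, then $S_u\preceq S$. This gives connectivity. Finally, $u^+$ normalises $S_u$.

(3) Here $u^\perp=\partial\Delta\subseteq L$, so $Y\subseteq u^{\perp\perp}$. If $u\in Y$, then $u\in Y_0$, which is false. ∎

Let $e$ be an edge of $\mathcal T$ at $o$ which lies over $e_\Delta$. Its *branch* $\mathfrak B_e$ is the set of factors $gXg^{-1}$, where $g\in G_{Y^+}$ satisfies $ge_\Delta=e$, and $X\in\mathfrak F_Y$ is standard with component $\Delta$. By Lemma 4.1, the branch is a connected subgraph of $\mathfrak F_Y$ if $|\Delta|\ge2$, and is empty otherwise. By Lemmas 2.1(1) and 3.5(1), every rational factor in $\mathfrak F_Y$ which is tied to $Y$ lies in a branch.

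For a factor $X$ of type $S$, define a subtree $\widehat\tau(X)$ of $\widehat{\mathcal T}$. It is the single vertex $R(X)x_{\Delta(S)}$ if $Y\not\subseteq S^+$, and it is $R(X)\Theta$ otherwise. The latter is connected, because each generator of $G$ fixes a vertex of $\Theta$. For rational $X$ we define $\tau(X)\subseteq\mathcal T$ in the same way, using $R(X)\cap G$. If $\widehat\tau(X)$ contains a centre $go$, then $gYg^{-1}\preceq X$.

**Lemma 4.2.**
1. *Tied standard factors in $\mathfrak F_Y$ have the same component.*
2. *If finitely many rational factors are pairwise tied, their subtrees $\tau$ have a common outer vertex.*

*Proof.* (1) Adjacent factors are simultaneously conjugate to standard ones, so their subtrees $\widehat\tau$ meet by Lemma 4.1(1). A path in $\mathfrak F_Y$ between the two factors therefore gives a subtree which contains their leaves $x_{\Delta_1},x_{\Delta_2}$ and misses $o$. Its intersection with $\Theta$ is connected by (T1), so $\Delta_1=\Delta_2$.

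(2) By Lemmas 2.1(1) and 3.5(1), after translating by an element of $G$ the factors are standard. Each subtree then contains $\Theta$ or is a leaf of $\Theta$. These leaves coincide by (1). ∎

### 4.2. Blocks

Assume in this subsection that $Y$ is non-abelian. Then $G_Y$ is the free product of the free group on $Y_0$ and the groups $G_{\Delta\cap Y}$.

A *block* is a coset $a\widehat G_{\Delta\cap Y}$ with $a\in\widehat G_Y$ and $\Delta\cap Y\ne\emptyset$. It is *rational* if it meets $G$. For such $\Delta$ we have $\partial\Delta=L$. So we can identify the rational blocks with the edges at $o$ which lie over these $e_\Delta$.

A *subfactor* is a factor properly contained in $Y$. It has the form $aXa^{-1}$, with $X\in\mathfrak F_Y$ standard and $a\in\widehat G_Y$. We say that it *lies in* the block $a\widehat G_{\Delta(X)\cap Y}$. This is well defined by Lemma 4.1(1), and every block contains a subfactor by Lemma 4.1(2) and (3). Tied subfactors are simultaneously conjugate in $\widehat G_Y$ to standard ones, so they lie in the same block by Lemma 4.2(1).

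For a rational block $b$, let $\mathfrak B_b^0\subseteq\mathfrak B_b$ be the set of rational subfactors lying in $b$.

**Lemma 4.3.** *Any two members of $\mathfrak B_b^0$ are joined by a sequence in $\mathfrak B_b^0$ whose consecutive terms are tied. Every member of $\mathfrak B_b$ which is tied to $Y$ is tied to a member of $\mathfrak B_b^0$.*

*Proof.* Let $X_0,\dots,X_n$ be a path in $\mathfrak B_b$, with $X_0$ tied to $Y$ and $X_n\in\mathfrak B_b^0$. Call $i$ *active* if $Y\cap N(X_i)\ne1$. For active $i$, choose a constituent $X_i^*$ of this group, taking $X_i^*=X_i$ if $X_i\le Y$. Then $X_i^*$ lies in $\mathfrak B_b^0$, and is equal or adjacent to $X_i$. If $0$ is not active, put $X_0^*=X_0$.

Let $i<j$, where $j$ is active, $i$ is active or zero, and no index between them is active. It suffices to show that $X_i^*$ and $X_j^*$ are tied. Suppose that both lie in $\mathfrak F_Z$. If $Y\in\mathfrak F_Z$, we join them through $Y$. Otherwise $Z\le Y$, since $Z$ does not commute with $X_j^*$. For $i\le l\le j$, the group $Y\cap N(X_l)$ is trivial or normalises one of $X_i^*$ and $X_j^*$. So it does not contain $Z$. Hence $X_i^*,X_i,\dots,X_j,X_j^*$ joins them in $\mathfrak F_Z$. ∎

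**Lemma 4.4.** *Let $\Phi$ be as in Proposition 3.3, and suppose that $Y'$ is standard. There is a bijection $b\mapsto b'$ from the blocks of $Y$ to the blocks of $Y'$ such that a subfactor $X$ lies in $b$ if and only if $X'$ lies in $b'$. It is equivariant under $\widehat H\cap N(Y)$.*

*Proof.* The subfactors form finitely many open orbits under $\widehat H\cap N(Y)$, so the equivariant map $X\mapsto X'$ is continuous on them. Let $b$ be rational. By Lemma 4.3, the images of the members of $\mathfrak B_b^0$ lie in one block. These members are dense among the subfactors in $b$, so the images of all subfactors in $b$ lie in that block. Every block is a translate of a rational one under $\widehat H\cap N(Y)$. Thus we obtain a map on blocks, and $\Phi^{-1}$ gives its inverse. ∎

## 5. Twists and markings

From now on $H\le G$ is open, $H'\le G'$ is open and split, and $\Phi:\widehat H\to\widehat{H'}$ is an isomorphism. In this section we define the operation that modifies $\Phi$, and the structure that measures our progress. For a factor $X$ of $\widehat G$ put
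$$\rho'_X=\rho_{t(X')},\qquad G'_X=G'_{t(X')},\qquad B_X=H'\cap G'_X,\qquad H_X=\{h\in H:\Phi(h)\in X'\}.$$
Since $H'$ is split, $\rho'_X(\widehat{H'})=\widehat B_X$. Note that $H_X\le\widetilde X$.

### 5.1. Twists

Suppose that the factors $Y$ and $Y'$ are standard. We use the notation of Section 4, and put
$$L'=Y'^\perp,\qquad K=H\cap N(Y),\qquad B=B_Y,\qquad \chi=\rho'_Y\Phi|_K:K\to\widehat B.$$
Thus $\Phi(k)=\chi(k)\,\rho_{L'}\Phi(k)$ for $k\in K$. For an edge $e$ of $\mathcal T$ at $o$, let $K_e$ be its stabiliser in $K$, and let $x_e$ be its outer end.

A *twisting datum* consists of a homomorphism $\chi_1:K\to B$ with $\chi_1(H_Y)=B$, and elements $z_e\in\widehat B$, one for each edge at $o$, such that
$$z_{ke}=\chi_1(k)\,z_e\,\chi(k)^{-1}\qquad(k\in K). \tag{5.1}$$

**Proposition 5.1.** *Given a twisting datum, there are an isomorphism $\Phi_1:\widehat H\to\widehat{H'}$ and elements $c_x\in\widehat{H'}$, indexed by the outer vertices of $\mathcal T$, with the following properties.*
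1. *We have $c_{x_e}=z_e$, and $\Phi_1(h)=c_{hx}\Phi(h)c_x^{-1}$ for $h\in H$. For $k\in K$ we have $\Phi_1(k)=\chi_1(k)\,\rho_{L'}\Phi(k)$.*
2. *The element $c_x^{-1}c_y$ is a product of elements of factors $(hYh^{-1})'$, where $h\in H$ and $ho\in[x,y]$.*
3. *If $W$ is a rational factor and $x\in\tau(W)$ is outer, the factor assigned to $W$ by $\Phi_1$ is $c_xW'c_x^{-1}$.*

*Proof.* Let $x,y$ be adjacent to a common centre. If this centre is not in $Ho$, put $\gamma(x,y)=1$. Otherwise write $x=hx_e$ and $y=hx_f$ with $h\in H$, and put
$$\gamma(x,y)=\Phi(h)\,z_e^{-1}z_f\,\Phi(h)^{-1}.$$
By (5.1), this does not depend on $h$. Since $\mathcal T$ is a tree, there are unique elements $c_x$ with $c_{x_e}=z_e$ and $c_x^{-1}c_y=\gamma(x,y)$.

We have $\gamma(hx,hy)=\Phi(h)\gamma(x,y)\Phi(h)^{-1}$. So $\Phi_1(h)=c_{hx}\Phi(h)c_x^{-1}$ does not depend on $x$. It follows that $\Phi_1$ is a homomorphism. It extends to $\widehat H$, and satisfies (1) and (2).

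The image $J$ of $\Phi_1$ contains $\Phi_1(H_Y)=B$, and hence all $z_e$. If $c_{hx_e}\in J$, then $\Phi(h)\in J$ by (1), and so $c_{hx_f}\in J$ for all $f$. By induction along $\mathcal T$, all $c_x$ lie in $J$. Hence $\Phi(H)\le J$, and $\Phi_1$ is onto. Finitely generated profinite groups are Hopfian, so $\Phi_1$ is an isomorphism.

To prove (3), let $P=\widetilde W$ if $Y\subseteq t(W)$, and $P=C(W)$ otherwise. Let $P'$ correspond to $P$ under $\Phi$. If $ho\in\tau(W)$, then $hYh^{-1}\le P$. By (2), $c_x^{-1}c_y\in P'$ for all outer $x,y\in\tau(W)$. The group $H\cap P$ preserves $\tau(W)$. So the automorphism
$$\alpha(h)=\Phi^{-1}\big(c_x^{-1}\Phi_1(h)c_x\big)$$
of $\widehat H$ maps $P\cap\widehat H$ into itself. By Proposition 3.3, $\alpha^n(P\cap\widehat H)=P_n\cap\widehat H$ for a descending chain of parabolic subgroups $P_n$. This chain stabilises by Lemma 2.2(1), and therefore $P_1=P$. Since $P$ determines $W$, the automorphism $\alpha$ fixes the factor $W$. ∎

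### 5.2. Markings

A set $\mathcal E$ of rational factors is *closed* if it is $H$-invariant and contains, with each $X$, all rational factors contained in $\widetilde X$.

**Definition 5.2** (Marking). A *marking* of a closed set $\mathcal E$ assigns to each $X\in\mathcal E$ a left coset $r(X)$ of $G'_X$ in $\widehat{G'_X}$. A point $g\in R(X')$ is *$X$-integral* if $\rho'_X(g)\in r(X)$. We require the following for all $X\in\mathcal E$.

- **(M1)** For $h\in H$ we have $r(hXh^{-1})=\rho'_X(\Phi(h))\,r(X)$.
- **(M2)** Let $W$ be a rational factor tied to $X$. If $g\in R(X')\cap R(W')$ is $U$-integral for all constituents $U$ of $X\cap N(W)$, then $g$ is $X$-integral.
- **(M3)** If $g$ is $X$-integral, then $\Phi(H_X)=gB_Xg^{-1}$.

Condition (M2) makes sense. The factors $U$ are rational by Lemma 2.1(1). Their images $U'$ are the maximal factors in $X'\cap N(W')$, that is, its constituents. In particular $g\in R(U')$.

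## 6. Extending a marking

This section is devoted to the inductive step.

**Proposition 6.1.** *Let $\mathcal E$ be a closed set with a marking for $\Phi$. Let $Y\notin\mathcal E$ be a rational factor such that all other rational factors contained in $\widetilde Y$ belong to $\mathcal E$. Then the union of $\mathcal E$ and the $H$-orbit of $Y$ has a marking for some isomorphism $\Phi_1:\widehat H\to\widehat{H'}$.*

We may replace $H$ by a conjugate in $G$, and compose $\Phi$ with conjugation by an element of $\widehat{G'}$, transporting the marking. So we assume that $Y$ and $Y'$ are standard, and use the notation of Section 5.1.

### 6.1. Positions of branches

Let $X\in\mathfrak F_Y$ be rational and tied to $Y$. The set $R(Y')\cap R(X')$ is a coset of $\widehat{G'}_{Y'^+\cap t(X')^+}$. So it contains a point $g$ which is $U$-integral for all constituents $U$ of $Y\cap N(X)$. We define the *position* of $X$ to be the coset
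$$r(Y;X)=\rho'_Y(g)\,G'_Y.$$
If $gn$ is another such point, then $\rho'_Y(n)\in\prod_UG'_U$. So the position does not depend on $g$. By (M1), $r(Y;kXk^{-1})=\chi(k)\,r(Y;X)$ for $k\in K$.

**Lemma 6.2.** *All members of a branch $\mathfrak B_e$ which are tied to $Y$ have the same position.*

*Proof.* Let $e$ lie over $e_\Delta$. If $\Delta\cap Y=\emptyset$, then $Y\cap N(X)=1$ for all $X\in\mathfrak B_e$. The branch is connected, so Lemma 3.5(3) applies to the images in $\widehat{G'}$ and gives the claim.

Otherwise $e$ is a rational block. By Lemma 4.3, it suffices to compare $X_1$ and $X_2$ when $Y,X_1,X_2$ are pairwise tied. By Lemma 2.1(1), the regions of $Y',X_1',X_2'$ have a common point $g$. We can choose it to be integral for all constituents of $Y\cap N(X_1)\cap N(X_2)$.

Let $W$ be a constituent of $Y\cap N(X_1)$. It is tied to $X_2$ by Lemma 3.5(2), and the constituents of $W\cap N(X_2)$ are among those just considered. By (M2), $g$ is $W$-integral. Thus $g$ computes $r(Y;X_1)$. By symmetry it also computes $r(Y;X_2)$. ∎

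We denote the common position by $r_e$, when the branch has a member tied to $Y$. Our aim is to find a twisting datum such that
$$z_er_e=G'_Y\quad\text{whenever } r_e\text{ is defined}. \tag{6.1}$$
Given $\chi_1$, it suffices to choose $z_e$ for one edge in each $K$-orbit, satisfying (6.1) and
$$\chi_1(k)=z_e\chi(k)z_e^{-1}\qquad(k\in K_e). \tag{6.2}$$
Formula (5.1) then defines the other $z_e$, and (6.1) holds for them because $\chi_1(K)\le G'_Y$. Note that (6.1) alone can always be solved, since $\widehat{G'_Y}=\widehat B\,G'_Y$.

**Lemma 6.3.** *The map $\rho_Y$ sends $H_Y$ isomorphically onto an open subgroup of $G_Y$, and $\chi(H_Y)$ is dense in $\widehat B$.*

*Proof.* Let $U$ run through the constituents of $\widetilde Y$ other than $Y$. They are abelian and belong to $\mathcal E$. Let $A$ be their product and $A'$ the product of the $U'$. Each hull $\widetilde U$ lies in $A$, since it is abelian, commutes with $Y$ and is properly contained in $\widetilde Y$. Likewise $\widetilde{U'}\le A'$. Hence $\Phi$ maps an open subgroup of $A$ into $A'$, and $H_Y\cap A=1$. So $\rho_Y$ is injective on $H_Y$.

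For $h\in H\cap\widetilde Y$, condition (M1) gives $\rho'_U\Phi(h)\in B_U$, and (M3) gives $B_U=\Phi(H_U)$. It follows that $H\cap\widetilde Y=H_Y\prod_UH_U$. Both $\rho_Y$ and $\chi$ vanish on each $H_U$. So $\rho_Y(H_Y)$ contains $H\cap G_Y$, and $\chi(H_Y)=\chi(H\cap\widetilde Y)$. The last group is dense in $\rho'_Y(\widehat{H'}\cap\widetilde{Y'})=\widehat B$. ∎

### 6.2. Case of an abelian factor

Suppose that $Y$ is abelian. We first show that $\chi(K_e)=1$ for every edge $e$ at $o$. Let $e$ lie over $e_\Delta$. The case $\Delta=\emptyset$ is trivial.

If $|\Delta|=1$, then by Lemma 4.1(3) the group $K_e$ centralises a non-abelian factor $X\ge Y$. So $\Phi(K_e)\le C(X')$, and the type of $C(X')$ is disjoint from $Y'$. Hence $\chi(K_e)=1$.

Let $|\Delta|\ge2$, let $k\in K_e$, and let $w$ be a vertex of $Y'$. Choose a path $X_0,\dots,X_n=kX_0k^{-1}$ in $\mathfrak B_e$. The translates of $\bigcup_j\Sigma_w(X_j')$ under the closed subgroup generated by $\Phi(k)$ form a $\Phi(k)$-invariant subtree. By (3.1), it has no edge $f$ with $Z_f=Y'$. On the other hand, all edges $f$ of the invariant subtree $\Sigma_w(Y')$ have $Z_f=Y'$. By (T3), $\Phi(k)$ fixes a vertex of $\mathcal T_w$, so its $w$-coordinate vanishes. Thus $\chi(k)=1$.

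Let $\Lambda$ be the largest torsion-free abelian quotient of $K$ in which all $K_e$ die. Both $\chi$ and $\rho_Y$ factor through $\Lambda$. The closure of $H_Y$ in $\widetilde Y$ is its pro-$\mathcal C$ completion, and $\Phi$ maps it isomorphically onto $\widehat B$ by Lemma 6.3. In particular $H_Y\cong B$.

The map $H_Y/pH_Y\to\Lambda/p\Lambda$ is injective for every prime $p$. For $p\in\pi$ this is seen by applying $\chi$. For $p\notin\pi$ it is seen by applying $\rho_Y$, because $\rho_Y(H_Y)$ has index prime to $p$ in $G_Y$. Hence $H_Y$ is a direct summand of $\Lambda$.

Let $\chi_1$ be the composite of $K\to\Lambda$, a retraction $\Lambda\to H_Y$, and an isomorphism $H_Y\to B$. Condition (6.2) holds for any choice of $z_e$. So there is a twisting datum satisfying (6.1).

### 6.3. Case of a non-abelian factor

Suppose that $Y$ is non-abelian. Let $D=\rho_Y(K)$, an open subgroup of $G_Y$. The subgroups $C(Y)=\widehat G_L$ and $C(Y')=\widehat{G'}_{L'}$ correspond. So $\chi$ induces an isomorphism $\bar\chi:\widehat D\to\widehat B$. By Lemma 6.3, $\rho_Y(H_Y)$ is open and dense in $D$, so it equals $D$.

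By the Kurosh theorem,
$$D=D_1*\dots*D_m*F,$$
where $F$ is free and the $D_i$ are the stabilisers of suitable representatives $b_i$ of the $D$-orbits of rational blocks. These also represent the $\widehat D$-orbits of all blocks. By Lemma 4.4, the Kurosh decomposition of $B$ has the form
$$B=B_1*\dots*B_m*F^*,$$
where $B_i$ is the stabiliser of a rational block $b_i^*$ in the $\widehat B$-orbit of $b_i'$. Factoring out the normal closure of the block stabilisers shows that $F$ and $F^*$ have isomorphic completions. So they have the same rank.

**Lemma 6.4.** *There is $z_i\in\widehat B$ with $z_ir_{b_i}=G'_Y$ such that $\varphi_i(d)=z_i\bar\chi(d)z_i^{-1}$ defines an isomorphism $\varphi_i:D_i\to B_i$.*

*Proof.* Write $b=b_i$. For $X\in\mathfrak B_b^0$, let $g$ compute the position of $X$, and put $a_X=\rho'_Y(g)$. Then $a_X$ lies in $r_b$, in $b'$ and in $R(X')$. It is $U$-integral for all constituents $U$ of $Y\cap N(X)$.

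Choose $z\in\widehat B$ with $zr_b=G'_Y$. Then $zb'$ is a rational block in the $\widehat B$-orbit of $b_i^*$, and hence in its $B$-orbit. Multiplying $z$ by an element of $B$, we obtain $z_i$ with $z_ir_b=G'_Y$ and $z_ib'=b_i^*$. The formula for $\varphi_i$ defines an isomorphism $\widehat D_i\to\widehat B_i$. Since $\bar\chi(D_i)$ preserves $r_b$, we have $\varphi_i(D_i)\le\widehat B_i\cap G'=B_i$. It remains to prove equality.

The map $f(X)=z_iX'z_i^{-1}$ is a $\varphi_i$-equivariant bijection from the subfactors in $b$ to the subfactors in $b_i^*$, and it preserves ties. It sends $\mathfrak B_b^0$ into $\mathfrak B_{b_i^*}^0$, because $z_ia_X\in G'_Y$. We make these two sets into graphs by joining tied subfactors. They are connected by Lemma 4.3. We check two properties of $f$.

*First, $f$ is bijective on orbits of vertices and of oriented edges.* Translate a rational block to $\widehat G_{\Delta\cap Y}$. The ordered tied pairs of subfactors in it form a finite union of spaces $\widehat G_{\Delta\cap Y}/\widehat G_S$. By Lemma 2.1(1), the rational pairs are the points of $G_{\Delta\cap Y}/G_S$. So the orbits of an open subgroup of $G_{\Delta\cap Y}$ on rational pairs are in bijection with the orbits of its closure on all pairs. The same holds for single subfactors. Apply this to $D_i$ and $B_i$.

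*Second, $\varphi_i$ is surjective on vertex stabilisers.* Since $H'$ is split, the stabiliser of $f(X)$ in $B$ is
$$\prod_Uz_ia_XB_Ua_X^{-1}z_i^{-1},$$
where $U$ runs through the constituents of $Y\cap N(X)$. By (M3), $a_XB_Ua_X^{-1}=\Phi(H_U)$. This group lies in $Y'\cap N(X')$. So $H_U\le K\cap N(X)$, and $\chi=\Phi$ on $H_U$. This proves the claim.

These two properties imply that $f$ maps the edges at $X$ onto the edges at $f(X)$. By connectivity, $f$ is onto $\mathfrak B_{b_i^*}^0$. Fix $X\in\mathfrak B_b^0$ and let $y\in B_i$. Then $y\cdot f(X)=f(X_1)$ for some $X_1\in\mathfrak B_b^0$. By the first property, $X_1=d\cdot X$ with $d\in D_i$. So $\varphi_i(d)^{-1}y$ fixes $f(X)$, and it lies in $\varphi_i(D_i)$ by the second property. ∎

The maps $\varphi_i$ and any isomorphism $F\to F^*$ define an isomorphism $\varphi:D\to B$. Put $\chi_1=\varphi\rho_Y|_K$. Then $\chi_1(H_Y)=B$. For $e=b_i$, take $z_e=z_i$, so that (6.1) and (6.2) hold. If $e$ is not a block, then $K_e\le\widehat G_L$, so $\chi$ and $\chi_1$ vanish on $K_e$ and (6.2) is automatic. We again have a twisting datum satisfying (6.1).

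### 6.4. The new marking

Let $\Phi_1$ and $c_x$ be given by Proposition 5.1. By part (3) of that proposition, passing to $\Phi_1$ does not change the maps $\rho'_X$. It replaces $R(W')$ by $c_xR(W')$, for any outer vertex $x\in\tau(W)$. Define
$$r_1(X)=\rho'_X(c_x)\,r(X)\quad(X\in\mathcal E,\ x\in\tau(X)\text{ outer}),\qquad r_1(hYh^{-1})=\rho'_Y(\Phi_1(h))\,G'_Y\quad(h\in H).$$

The second formula is well defined because $\chi_1(K)\le G'_Y$. For the first, let $ho\in\tau(X)$ with $h\in H$. Then $hYh^{-1}\preceq X$. Since $\mathcal E$ is closed, $hYh^{-1}$ is not contained in $X$. So it is a different factor commuting with $X$, and the types of $Y'$ and $X'$ are disjoint. By Proposition 5.1(2), the element $\rho'_X(c_x)$ does not depend on $x\in\tau(X)$.

Condition (M1) follows from Proposition 5.1(1). We check the other two conditions, first for $X\in\mathcal E$.

In (M2), the factors $X$, $W$ and the constituents $U$ are pairwise tied. By Lemma 4.2(2), their subtrees have a common outer vertex $x$. All regions and cosets involved are translated by the same element $c_x$, so (M2) is preserved.

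The group $H_X$ consists of the elements of $H\cap\widetilde X$ killed by $\rho'_U\Phi$ for all constituents $U\ne X$ of $\widetilde X$. Condition (M3) says that $\rho'_X\Phi(H_X)=aB_Xa^{-1}$ for $a\in r(X)$. All constituents $U$ of $\widetilde X$, including $X$, belong to $\mathcal E$. On $H\cap\widetilde X$, the map $\rho'_U\Phi_1$ is the conjugate of $\rho'_U\Phi$ by $\rho'_U(c_x)$, where $x\in\tau(U)$. So $H_X$ is unchanged and (M3) is preserved.

By equivariance, it remains to consider $Y$. The factor $Y'$ and the group $H_Y$ are unchanged, and $\Phi_1(H_Y)=B$. This is (M3).

For (M2), let $W$ be rational and tied to $Y$. If $Y\preceq W$, there is nothing to prove. Otherwise $W\in\mathfrak B_e$ for some $e$. Then $\tau(W)=\{x_e\}$, and $\tau(U)=\{x_e\}$ for all constituents $U$ of $Y\cap N(W)$. So the points satisfying the hypothesis of (M2) for $\Phi_1$ are the points $z_eg$, where $g$ computes the position $r_e$ of $W$. By (6.1), $\rho'_Y(z_eg)\in z_er_e=G'_Y$. This proves Proposition 6.1. ∎

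## 7. Commensurability is detected by completions

We now deduce the results stated in the introduction.

*Proof of Theorem 1.2.* We start from the empty marking. If a closed set $\mathcal E$ misses a rational factor, choose such a factor $Y$ with minimal hull. Any other factor contained in $\widetilde Y$ has a strictly smaller hull. So Proposition 6.1 applies, and the enlarged set is closed. There are finitely many $H$-orbits of rational factors. Hence, after finitely many steps, all of them are marked for some isomorphism $\Phi$.

Let $X_1,\dots,X_n$ be the constituents of $\widehat G$. Their images are the constituents of $\widehat{G'}$. Choose $g_i\in r(X_i)$ and put $g=g_1\cdots g_n$. By (M1), $\Phi(H)$ preserves the coset $gG'$. So
$$g^{-1}\Phi(H)g\le G'\cap\widehat{H'}=H'.$$
By (M3), the left-hand side contains $\prod_iB_{X_i}$, which equals $H'$ because $H'$ is split. Thus $h\mapsto g^{-1}\Phi(h)g$ is an isomorphism from $H$ onto $H'$. ∎

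*Proof of Theorem 1.1 and Corollaries 1.3 and 1.4.* Isomorphic open subgroups of $G$ and $G'$ have isomorphic closures. Conversely, let $\Phi:M\to M'$ be an isomorphism between open subgroups of $\widehat G$ and $\widehat{G'}$. Choose $Q\in\mathcal C$ and a homomorphism $G'\to Q$ whose kernel lies in $M'$. The intersection $H'$ of the kernels of all homomorphisms $G'\to Q$ is open, fully invariant and contained in $M'$. We have $\Phi^{-1}(\widehat{H'})=\widehat H$ for an open subgroup $H\le G$, and $H\cong H'$ by Theorem 1.2.

Taking for $\mathcal C$ all finite groups gives Theorem 1.1. Taking all finite $p$-groups gives Corollary 1.3. Finitely generated groups with the same finite quotients have isomorphic profinite completions [RZ, Section 3.2]. So Corollary 1.4 follows from Theorem 1.1. ∎

We finish by showing that Theorem 1.2 fails for arbitrary normal subgroups $H'$. The example uses the classical determinant obstruction for automorphisms of free groups.

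**Example 7.1.** Let $F$ be free of rank two, and let $x\mapsto\bar x$ be its natural map onto $(\mathbb Z/5)^2$, with kernel $N$. For $k=1,2$, let $\theta_k=\operatorname{diag}(1,k)$ and
$$H_k=\{(x,y)\in F\times F:\bar y=\theta_k\bar x\}.$$
These are normal subgroups of index $25$ in the RAAG $F\times F$. By Gaschütz's lemma, $\theta_2$ lifts to an automorphism of the profinite completion of $F$. So $H_1$ and $H_2$ have isomorphic profinite completions.

The elements of $H_k$ with non-abelian centraliser are those of $N\times1$ and $1\times N$. An isomorphism $H_1\to H_2$ would therefore preserve or exchange these two subgroups. Passing to the quotients by them, we would get automorphisms $\alpha,\beta$ of $F$ with $\bar\beta=\theta_2\bar\alpha$. Automorphisms of $F$ have determinant $\pm1$, whereas $2\not\equiv\pm1\pmod 5$. Hence $H_1\not\cong H_2$.
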